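\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title[Rational points of large height on bielliptic curves]{Rational points of large height on genus 2 bielliptic curves with a rank 1 quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
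Bianchi and Padurariu determined the rational points on several hundred genus $2$ bielliptic curves of rank $2$ using quadratic Chabauty and the Mordell--Weil sieve, a procedure that is not known to terminate in general. We show that on every such curve the rational points, apart from at most one orbit of four points, satisfy an explicit height bound that is linear in the height of the curve. More generally, over any number field, if one elliptic quotient has rank at most $1$ and the other has rank $r$, there are at most $r$ exceptional orbits. The result holds for arbitrary subgroups of these ranks, and in that form the number $r$ is optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix a number field $K$ and a smooth projective curve $X/K$ with Jacobian $J$. This article is about the heights of the points of $X(K)$ when the following hold:
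\begin{enumerate}[label=(\roman*)]
\item\label{ass:1} $X$ has genus $2$;
\item\label{ass:2} $X$ is bielliptic over $K$;
\item\label{ass:3} one of the two elliptic quotients of $X$ has rank at most $1$ over $K$.
\end{enumerate}
By \ref{ass:1} and \ref{ass:2}, we may write
\begin{equation}\label{eq:X}
X\colon y^2=f(x)=a_6x^6+a_4x^4+a_2x^2+a_0 .
\end{equation}
The elliptic quotients $E_1$ and $E_2$ correspond to the involutions $(x,y)\mapsto(-x,\pm y)$. We measure the size of \eqref{eq:X} by the logarithmic height $h(X)=h(a_6:a_4:a_2:a_0)$.

Faltings' theorem says that $X(K)$ is finite, but it gives no bound for the heights of its points. Such a bound is easy to obtain if one of the $E_i$ has rank $0$. If $E_1$ and $E_2$ are isogenous and of rank $1$, one is provided by the method of Manin and Demjanenko \cite[\S 5.2]{Serre}; see \cite{CVV} for explicit results in this direction, and \cite{GP} for curves with many automorphisms. None of these methods applies to a general curve whose two quotients have rank $1$.

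Such curves are treated one at a time by $p$-adic methods, either by elliptic curve Chabauty \cite{FW} or by the quadratic Chabauty method of Balakrishnan and Dogra \cite{BD, Bianchi, BBBM}. For $K=\Q$ and quotients of rank $1$, Bianchi and Padurariu \cite[Theorem 2.3]{BP} give a locally analytic function $\tilde\rho$ and a finite set $\Omega$ with
\[
X(\Q)\subseteq A=\{z\in X(\Q_p):\tilde\rho(z)\in\Omega\}.
\]
They remove the superfluous points of $A$ with the Mordell--Weil sieve. This is their main tool for computing $\#X(\Q)$ on a database of $413$ curves \cite[Theorem 1.2]{BP}. However, a point of $A$ can only be computed to finite precision, and it is not known that the sieve will eventually discard it when it is not rational. The same difficulty affects the deeper Chabauty--Kim sets, which by work of Zehavi \cite{Zehavi} are eventually finite whatever the rank.

Diophantine approximation gives information of another kind. The inequalities of Mumford \cite{Mumford} and Vojta \cite{Vojta91, Bombieri} bound the number of points above an effective height by a constant times an exponential in the rank; see Alp\"oge \cite{Alpoge} for genus $2$, and Yu, Yuan and Zhou \cite{YYZ} for a completely explicit treatment. These inequalities say that two large points with almost the same direction in $J(K)\otimes\R$ have heights that are neither very close nor very far apart. They say nothing about the ratios in between, so a single direction may still carry many points.

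In this article we treat all ratios, under assumption \ref{ass:3}. We prove that two large points with linearly dependent images in $E_1$ have almost orthogonal images in $E_2$, unless they have the same value of $x^2$ (Theorem \ref{thm:main}). The two estimates behind this are proved in Section \ref{sec:heights}, and the consequences for rational points are drawn in Section \ref{sec:points}. Our main result is the following.

\begin{thm}\label{thm:intro}
Let $X$ be a genus $2$ curve of the form \eqref{eq:X} over a number field $K$. Suppose that one of $E_1(K)$, $E_2(K)$ has rank at most $1$, and let $r$ be the rank of the other. Then, apart from those lying above at most $r$ values of $x^2$, all points $(x,y)\in X(K)$ satisfy
\[
h(x)\le 10^{20}(r+1)^{14}\,(h(X)+3).
\]
\end{thm}

The bound does not involve $K$, generators of the Mordell--Weil groups, or an auxiliary prime. For the class of curves studied in \cite{BP}, it reads as follows.

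\begin{cor}\label{cor:rank2}
Let $X/\Q$ be a genus $2$ curve of the form \eqref{eq:X} whose Jacobian has rank $2$. With the possible exception of one quadruple $(\pm x,\pm y)$, all its rational points satisfy $h(x)\le 2\cdot10^{24}(h(X)+3)$. In particular, there is an algorithm which terminates on every such curve and returns a set of $N$ rational points, with $\#X(\Q)\in\{N,N+4\}$.
\end{cor}

Thus, however large $A$ and $\Omega$ are, a finite search accounts for all the rational points of $A$ up to one orbit. If we do not insist on explicit constants, the same is true for all genus $2$ curves satisfying the quadratic Chabauty condition of \cite{BD}.

\begin{thm}\label{thm:general}
Let $X/\Q$ be any genus $2$ curve such that the rank of $J(\Q)$ is at most the rank of the N\'eron--Severi group of $J$ over $\Q$. From $X$ and a basis of the latter group one can compute a height bound that holds for all but at most four points of $X(\Q)$.
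\end{thm}

\begin{rmk}
We cannot decide whether the exceptional points exist, so these results fall short of the effective Mordell conjecture for the curves in question. The constants are also far too large to replace the computations of \cite{BP}. On the other hand, we prove Theorem \ref{thm:intro} for arbitrary subgroups of $E_i(\Qbar)$ of the given ranks, and in that generality neither the number $r$ nor the linear dependence on $h(X)$ can be improved (\S\ref{subsec:sharp}). For large quadratic twists of rank $2$, one non-Weierstrass rational point determines all the others (\S\ref{subsec:twists}).
\end{rmk}

\subsection{Notation}
We write $h$ for the absolute logarithmic Weil height. For a non-zero vector, matrix or polynomial, $h$ denotes the projective height of its coefficients, taken with the maximum norm. The absolute values $|\cdot|_v$ of a number field $L$ extend the standard ones on $\Q$, and sums $\sum_v$ over the places of $L$ are weighted by $[L_v:\Q_v]/[L:\Q]$. We put $\chi_v=1$ if $v$ is archimedean and $\chi_v=0$ otherwise.

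\section{Almost orthogonality for genus 2 bielliptic curves}\label{sec:main}
Let $X$ be a genus $2$ curve over $\Qbar$ given by \eqref{eq:X}, so that $a_0a_6\neq0$, and put
\[
\hh=h(X)+3 .
\]
We use the models
\[
E_1\colon s^2=a_6t^3+a_4t^2+a_2t+a_0,\qquad E_2\colon s^2=a_0t^3+a_2t^2+a_4t+a_6,
\]
with origin $\infty$, and we write $t_i$ for the function $t$ on $E_i$. The quotient maps are
\[
\varphi_1(x,y)=(x^2,y),\qquad \varphi_2(x,y)=(x^{-2},yx^{-3}).
\]
Let $\sigma_1(x,y)=(-x,y)$ and $\sigma_2(x,y)=(-x,-y)$. Then $\varphi_i\circ\sigma_i=\varphi_i$, while $\varphi_i\circ\sigma_j=-\varphi_i$ for $j\ne i$.

The canonical height $|P|^2=\frac12\lim_n 4^{-n}h(t_i(2^nP))$ defines an inner product $\ip{\cdot}{\cdot}$ on $E_i(\Qbar)\otimes\R$. Linear dependence of points always refers to this vector space. Given $z,z'\in X(\Qbar)$, we write $h(z)=h(x(z))$ and
\[
u=\varphi_1(z),\quad w=\varphi_2(z),\qquad u'=\varphi_1(z'),\quad w'=\varphi_2(z').
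\]

\begin{lemma}\label{lemma:diff}
For $P\in E_i(\Qbar)$ and $z\in X(\Qbar)$, we have
\[
\bigl|h(t_i(P))-2|P|^2\bigr|\le4\hh,\qquad \bigl|h(z)-|\varphi_i(z)|^2\bigr|\le 2\hh .
\]
In particular, if $h(z)>2\hh$, then $x(z)\notin\{0,\infty\}$ and $y(z)\ne0$.
\end{lemma}
\begin{proof}
After rescaling $s$, the cubic defining $E_i$ is $t^3+At^2+Bt+C$, where $h(1:A:B:C)=h(X)$. The duplication formula is
\[
t(2P)=\frac{t^4-2Bt^2-8Ct+B^2-4AC}{4(t^3+At^2+Bt+C)} .
\]
Let $c_v=\max\{1,|A|_v,|B|_v,|C|_v\}$. Use the $\ell^1$-norm at archimedean places and the maximum norm elsewhere. The numerator and denominator then have norms at most $16^{\chi_v}c_v^2$ and $16^{\chi_v}c_v$, so $h(t(2P))\le4h(t(P))+2h(X)+\log16$. Viewed as binary quartic forms, they have an invertible $8\times8$ Sylvester matrix, whose cofactors are bounded by $16^{7\chi_v}c_v^{11}$. Cramer's rule and the product formula give
\[
4h(t(P))\le h(t(2P))+11h(X)+\log(8\cdot16^7).
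\]
Hence $|h(t(2P))-4h(t(P))|\le11\hh$, and the first inequality follows by telescoping. The second follows because $h(t_i(\varphi_i(z)))=2h(z)$. Finally, if $y(z)=0$, then $\varphi_1(z)$ is torsion.
\end{proof}

We need two inequalities for pairs of points. The first applies when the heights are very different.

\begin{prop}\label{prop:far}
Let $0<\eta\le1/100$. If $h(z)\ge\eta^{-3}\hh$ and $h(z')\ge\eta^{-2}h(z)$, then
\[
\ip{u}{u'}^2+\ip{w}{w'}^2\le(1+17\eta)^2\,h(z)h(z').
\]
\end{prop}
\begin{proof}
See \S\ref{subsec:far}.
\end{proof}

The second applies to any given ratio of heights, once the points are large enough.

\begin{prop}\label{prop:near}
Suppose that $x(z)^2\ne x(z')^2$ and that $u'=\lambda u$ in $E_1(\Qbar)\otimes\R$, with $|\lambda|\ge1$. If $Q\ge100$ and $|u|\ge6\lambda^2Q^3\sqrt\hh$, then
\[
|\ip{w}{w'}|\le\frac{89}{Q}\,|u||u'| .
\]
\end{prop}
\begin{proof}
See \S\ref{subsec:near}.
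\end{proof}

\begin{thm}\label{thm:main}
Let $X/\Qbar$ be a genus $2$ curve of the form \eqref{eq:X}.
\begin{enumerate}[label=(\alph*)]
\item\label{main:a} Let $0<\epsilon\le1/2$, and let $z,z'\in X(\Qbar)$ have height at least $10^{20}\epsilon^{-14}\hh$. If $x(z)^2\ne x(z')^2$ and $u,u'$ are linearly dependent, then
\[
|\ip{w}{w'}|\le\epsilon\sqrt{h(z)h(z')} .
\]
\item\label{main:b} Let $\Gamma_1\subset E_1(\Qbar)$ and $\Gamma_2\subset E_2(\Qbar)$ be subgroups of ranks at most $1$ and at most $r$, respectively. Then $x^2$ takes at most $r$ values on
\[
\{z\in X(\Qbar):\varphi_1(z)\in\Gamma_1,\ \varphi_2(z)\in\Gamma_2,\ h(z)>10^{20}(r+1)^{14}\hh\}.
\]
\end{enumerate}
\end{thm}

\begin{rmk}
Proposition \ref{prop:far} is a form of Vojta's inequality \cite{Vojta91} in which the two factors of $J$ receive independent weights. Equal weights give the usual bound of about $1/\sqrt2$ for the cosine of the angle in $J$ (cf.\ \cite[\S1.3]{YYZ}), which does not force $w$ and $w'$ to be almost orthogonal. Our proof follows Bombieri's use of Siegel's lemma \cite{Bombieri}, and the zero estimate is a one-point variant of Vojta's version of Dyson's lemma \cite{Vojta89}. Proposition \ref{prop:near} takes the place of Mumford's inequality, and it is what makes the count in \ref{main:b} exact. It rests on Habegger's explicit form \cite{Hab17} of N\'eron's quasi-equivalence of heights. Bounds that are effective up to one exception have a precedent in Davenport's work on Thue's theorem \cite{Davenport}.
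\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) Put $\eta=\epsilon^2/40\le1/160$. Both heights exceed $\eta^{-3}\hh$. Suppose first that one of them is at least $\eta^{-2}$ times the other. By linear dependence and Lemma \ref{lemma:diff},
\[
\ip{u}{u'}^2=|u|^2|u'|^2\ge(1-2\eta^3)^2h(z)h(z')\ge(1-\eta)h(z)h(z').
\]
Proposition \ref{prop:far} then gives
\[
\ip{w}{w'}^2\le(35\eta+289\eta^2)h(z)h(z')\le\epsilon^2h(z)h(z').
\]

Otherwise, order the points so that $|u|\le|u'|$ and write $u'=\lambda u$. By Lemma \ref{lemma:diff}, the ratios $|u|^2/h(z)$ and $|u'|^2/h(z')$ lie between $0.999$ and $1.001$. Thus $\lambda^2\le1.01\eta^{-2}=1616\,\epsilon^{-4}$. For $Q=90/\epsilon$, we get
\[
6\lambda^2Q^3\sqrt\hh\le7.1\cdot10^9\epsilon^{-7}\sqrt\hh\le|u| .
\]
So Proposition \ref{prop:near} applies, and $|\ip{w}{w'}|\le\frac{89}{90}\epsilon|u||u'|\le\epsilon\sqrt{h(z)h(z')}$.

(b) If $r=0$, the set is empty by Lemma \ref{lemma:diff}. Let $r\ge1$, and suppose that the set contains points $z_0,\dots,z_r$ with distinct values of $x^2$. Put $\epsilon=1/(r+1)$ and consider the Gram matrix of the vectors $\varphi_2(z_j)/\sqrt{h(z_j)}$. By \ref{main:a}, its off-diagonal entries have absolute value at most $\epsilon$. By Lemma \ref{lemma:diff}, its diagonal entries are greater than $1-\epsilon=r\epsilon$. The matrix is strictly diagonally dominant, hence invertible, so $\Gamma_2$ has rank at least $r+1$. This is a contradiction.
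\end{proof}

\section{Height analysis}\label{sec:heights}
\subsection{Preliminaries}
Rescaling $y$ changes neither $\hh$ nor any of the heights and pairings above. We therefore assume in this section that $a_6=1$. Let $\|f\|_v$ be the sum of the $|a_i|_v$ if $v$ is archimedean, and their maximum otherwise. Then
\begin{equation}\label{eq:normf}
\|f\|_v\ge1,\qquad \sum_v\log\|f\|_v\le h(X)+\log4 .
\end{equation}

We use two results from the literature. The first is a weak form of the absolute Siegel lemma.

\begin{lemma}[{\cite[Lemma 2]{Hab17}}]\label{lemma:siegel}
Consider a homogeneous linear system over $\Qbar$ in $N$ unknowns whose matrix has height at most $B$. If the space of solutions has dimension at least $m\ge1$, there is a non-zero solution of height at most $\frac Nm(B+\log N)$.
\end{lemma}

\begin{thm}[{Habegger \cite[Theorem 1]{Hab17}}]\label{thm:habegger}
Let $P\in\Qbar[S,U]$ be irreducible, with $p=\deg_SP\ge1$ and $q=\deg_UP\ge1$, and put
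\[
\mathcal L=h(P)+\log\bigl(2^{\min\{p,q\}}(p+1)(q+1)\bigr).
\]
If $\alpha,\beta\in\Qbar$ and $P(\alpha,\beta)=0$, then
\[
\left|\frac{h(\alpha)}q-\frac{h(\beta)}p\right|\le5\sqrt{\mathcal L}\,\max\left\{\frac{h(\alpha)}q,\frac{h(\beta)}p\right\}^{1/2}.
\]
\end{thm}

We will estimate $h(P)$ by specialising at roots of unity.

\begin{lemma}\label{lemma:hP}
Let $P$ be as in Theorem \ref{thm:habegger}. Suppose that $h(\beta)\le B$ whenever $P(\zeta,\beta)=0$ for a root of unity $\zeta$. Then $h(P)\le qB+(p+q)\log2$.
\end{lemma}
\begin{proof}
Write $P=\sum_jP_j(S)U^j$ over a number field $L$, and let $|P|_v$ be the largest absolute value of a coefficient. As $P$ is irreducible, the $P_j$ have no common zero. Factoring $P(\zeta,U)$ shows that $h(P(\zeta,U))\le q(B+\log2)$. Averaging over the roots of unity of prime order $\ell$ gives
\[
\sum_v\frac1{\ell-1}\sum_{\zeta}\log\max_j|P_j(\zeta)|_v\le q(B+\log2),
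\]
where $v$ runs over the places of $L$ and $\zeta$ over the elements of order $\ell$ in $\overline{L_v}^{\times}$.

Since the $P_j$ generate the unit ideal, we have $\max_j|P_j(\zeta)|_v=1=|P|_v$ outside a finite set of places independent of $\ell$. At each remaining finite place, $\max_j|P_j(\zeta)|_v=|P|_v$ once $\ell$ is large, because $\zeta$ reduces to an element of order $\ell$ and a non-zero polynomial over the residue field has finitely many roots. At an archimedean place, the average tends to the mean of the continuous function $\log\max_j|P_j|_v$ on the unit circle. This mean is at least the logarithmic Mahler measure of each non-zero $P_j$, hence at least $\log|P|_v-p\log2$. Now let $\ell\to\infty$.
\end{proof}

\subsection{Size of Taylor coefficients}
\begin{lemma}\label{lemma:taylor}
Let $z=(x_0,y_0)\in X(\Qbar)$ with $h(z)\ge3\hh$. Put $\xi=x-x_0$ and $m_v=\max\{1,|x_0|_v\}$. There are $R_v>0$, almost all equal to $1$, with $-\sum_v\log R_v\le6h(z)$ and the following property. For $i,j\ge0$ and $l\in\{0,1\}$, the coefficient of $\xi^j$ in the expansion of $x^iy^l$ at $z$ has absolute value at most
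\[
R_v^{-j}\,(2^{\chi_v}m_v)^i\cdot2^{\chi_v}\max\{1,|y_0|_v\}.
\]
\end{lemma}
\begin{proof}
Put $R_v=c_v|f(x_0)|_v/(\|f\|_vm_v^5)$, where $c_v=1/64$ if $v$ is archimedean and $c_v=|4|_v$ otherwise. Then $R_v\le m_v$.

If $v$ is archimedean and $|\xi|_v\le R_v$, then
\[
|f(x_0+\xi)-f(x_0)|_v\le63\|f\|_vm_v^5R_v<|f(x_0)|_v .
\]
So $y$ is holomorphic on this closed disc, where $|y|_v\le2|y_0|_v$ and $|x|_v\le2m_v$. We conclude by Cauchy's estimate.

If $v$ is finite, write $f(x_0+\xi)=f(x_0)(1+4g(\xi))$. Then $g(0)=0$, and $g$ has Gauss norm at most $1$ for the radius $R_v$. The bound follows because $y=y_0\sqrt{1+4g}$ and $\sqrt{1+4T}\in\Z[[T]]$.

Finally, the product formula and \eqref{eq:normf} give
\[
-\sum_v\log R_v\le5h(z)+h(X)+\log1024\le5h(z)+3\hh\le 6h(z).\qedhere
\]
\end{proof}

\subsection{Order of vanishing}\label{subsec:dyson}
Fix $z,z'\in X(\Qbar)$ with local coordinates $\xi,\xi'$, and a real number $\kappa>0$. Define a valuation on $\Qbar[[\xi,\xi']]$ by
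\[
\nu\Bigl(\sum c_{jj'}\xi^j\xi'^{j'}\Bigr)=\min\{j/\kappa+j'\kappa:c_{jj'}\ne0\}.
\]
For an effective divisor $D$ on $X\times X$, let $\nu(D)$ be the valuation of a local equation at $(z,z')$. Put $F=\{z\}\times X$ and $F'=X\times\{z'\}$, so that $\nu(F)=1/\kappa$ and $\nu(F')=\kappa$.

\begin{lemma}\label{lemma:dyson}
Let $D$ be effective, with $D\cdot F>0$ and $D\cdot F'>0$. Then $\Sigma=D^2+3(D\cdot F)^2$ is non-negative, and
\[
\nu(D)\le\sqrt\Sigma+\frac{\Sigma}{\min\{\kappa\,D\cdot F,\ \kappa^{-1}D\cdot F'\}} .
\]
\end{lemma}
\begin{proof}
The intersection multiplicity of two power series satisfies
\begin{equation}\label{eq:mult}
I(g_1,g_2)\ge\nu(g_1)\nu(g_2).
\end{equation}
Indeed, if $\kappa^2=b/a$ with $a,b$ positive integers, the substitution $(\xi,\xi')\mapsto(\xi^a,\xi'^b)$ multiplies $I$ by $ab$ and turns $g_i$ into a series of multiplicity $\sqrt{ab}\,\nu(g_i)$. This proves \eqref{eq:mult} when $\kappa^2$ is rational, and the general case follows by continuity.

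We claim that every irreducible curve $C\ne F,F'$ satisfies
\begin{equation}\label{eq:C2}
C^2\ge\nu(C)^2-3\,C\cdot F .
\end{equation}
This is clear if $C$ is a fibre of either projection, since then $C^2=\nu(C)=0$. Otherwise, differentiating local equations of $C$ along the first factor gives a non-zero section of $(\mathcal O(C)\otimes\mathrm{pr}_1^*\Omega^1_X)|_C$, a line bundle of degree $C^2+2\,C\cdot F$. If $g$ is a local equation at $(z,z')$, then \eqref{eq:mult} gives
\[
C^2+2\,C\cdot F\ge I(g,\partial g/\partial\xi)\ge\nu(C)\bigl(\nu(C)-1/\kappa\bigr).
\]
It also gives $C\cdot F\ge\nu(C)/\kappa$, and \eqref{eq:C2} follows.

Write $D=D_0+mF+m'F'$, where $D_0=\sum n_iC_i$ contains neither $F$ nor $F'$. The numbers $C_i\cdot F$ are non-negative integers, so $\sum n_i^2\,C_i\cdot F\le(D\cdot F)^2$. Applying \eqref{eq:C2} to each component and \eqref{eq:mult} to each pair of distinct components, we get $D_0^2\ge\nu(D_0)^2-3(D\cdot F)^2$. Moreover, $D^2\ge D_0^2+m\,D\cdot F+m'D\cdot F'$. Hence
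\[
\Sigma\ge\nu(D_0)^2+\frac m\kappa\,(\kappa\,D\cdot F)+m'\kappa\,(\kappa^{-1}D\cdot F').
\]
The lemma follows, since $\nu(D)=\nu(D_0)+m/\kappa+m'\kappa$.
\end{proof}

\subsection{Points of very different heights}\label{subsec:far}
\begin{proof}[Proof of Proposition \ref{prop:far}]
Put $H=h(z)$, $H'=h(z')$ and
\[
\kappa=\sqrt{H'/H}\ge1/\eta\ge100,\qquad G=\sqrt{HH'}=\kappa H=H'/\kappa .
\]
Note that $\kappa\hh\le\eta^3G$. Applying $\sigma_1$, $\sigma_2$ or both to $z'$, we may assume that
\[
\ip{u}{u'}=\gamma G\cos\vartheta,\qquad\ip{w}{w'}=\gamma G\sin\vartheta,
\]
with $\gamma\ge0$ and $0\le\vartheta\le\pi/2$. We must show that $\gamma\le1+17\eta$.

Let $n$ tend to infinity; implied constants may depend on everything except $n$. Choose non-negative integers $\delta,\delta',e_1,e_2$ such that, up to $O(1)$,
\[
\delta=n\kappa,\quad\delta'=n/\kappa,\quad2e_1=n\sqrt{1-\eta^2}\cos\vartheta,\quad2e_2=n\sqrt{1-\eta^2}\sin\vartheta .
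\]
Put $k=2e_1+2e_2$, $d=\delta+k$ and $d'=\delta'+k$. For large $n$, we have $k\le\sqrt2\,n$ and $dd'\le1.45\kappa n^2$.

\emph{Step 1: The divisor.} Write $(x,y,x',y')$ for the coordinates on $X\times X$. Let $L$ and $L'$ be the polar divisors of $x$ and $x'$; they are numerically equivalent to $2F$ and $2F'$. Let $\mu_i=\varphi_i\circ\mathrm{pr}_1+\varphi_i\circ\mathrm{pr}_2$ and $D_i=\mu_i^*(\infty)$. Then $D_i^2=0$ and $D_i\cdot F=D_i\cdot F'=2$.

The divisor $D_1$ is the sum of the graphs of $\sigma_2$ and $\sigma_1\sigma_2$, and $D_2$ is the sum of the graphs of $\sigma_1$ and $\sigma_1\sigma_2$. A graph has self-intersection $-2$, and $\sigma_1,\sigma_2,\sigma_1\sigma_2$ have $2,2,6$ fixed points, so $D_1\cdot D_2=8$. It follows that the two classes $D_i-L-L'$ have self-intersection $-8$ and are orthogonal to each other, to $F$ and to $F'$. Therefore
\[
V=dL+d'L'-2e_1D_1-2e_2D_2
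\]
satisfies
\begin{equation}\label{eq:V}
V\cdot F=2\delta',\quad V\cdot F'=2\delta,\quad V^2=8(\delta\delta'-4e_1^2-4e_2^2)=8\eta^2n^2+O(n).
\end{equation}
For large $n$, we have $(K_{X\times X}-V)\cdot F<0$, so $h^2(V)=0$. By Riemann--Roch, $h^0(V)\ge4\eta^2n^2-O(n)$.

\emph{Step 2: A small section.} The functions $T_1=t_1\circ\mu_1$ and $T_2=a_0\,t_2\circ\mu_2$ have polar divisors $2D_1$ and $2D_2$. By the addition law, $T_i=N_i/M$, where $M=(x^2-x'^2)^2$ and
\begin{align*}
N_1&=(a_6x^2x'^2+a_2)(x^2+x'^2)+2a_4x^2x'^2+2a_0-2yy',\\
N_2&=(a_4x^2x'^2+a_0)(x^2+x'^2)+2a_2x^2x'^2+2a_6x^4x'^4-2xx'yy'.
\end{align*}
The monomials $x^iy^lx'^{i'}y'^{l'}$ with $l,l'\in\{0,1\}$ form a basis of the coordinate ring of the affine part of $X\times X$. Those with $i+3l\le d$ and $i'+3l'\le d'$ form a basis of $W=H^0(dL+d'L')$, so $\dim W\le4dd'$. Consider the linear system
\begin{equation}\label{eq:system}
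\Phi_{\alpha\beta}\,M^{\alpha e_1+\beta e_2}=\Phi_{00}\,N_1^{\alpha e_1}N_2^{\beta e_2}\qquad(\alpha,\beta\in\{0,1\})
\end{equation}
in the coefficients of four elements $\Phi_{\alpha\beta}\in W$. Comparing orders along each prime divisor shows that $(\Phi_{\alpha\beta})\mapsto\Phi_{00}$ identifies its solutions with $H^0(V)$.

To bound the height of the system, give the basis monomials the weights $\|f\|_v^{(l+l')/2}$. Take the weighted $\ell^1$-norm on the coordinate ring if $v$ is archimedean, and the weighted maximum norm otherwise. This norm is submultiplicative and bounds each coefficient, and $M,N_1,N_2$ have norm at most $4^{\chi_v}\|f\|_v$. By \eqref{eq:normf}, and since $\log16<3$, the matrix of \eqref{eq:system} has height at most $(k/2+1)\hh$. For large $n$, Lemma \ref{lemma:siegel} gives a solution $\Phi=(\Phi_{\alpha\beta})$ with $\Phi_{00}\ne0$ and
\begin{equation}\label{eq:hPhi}
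h(\Phi)\le\frac{16dd'}{4\eta^2n^2}\cdot\frac{k\hh}2+o(n)\le4.2\,\eta^{-2}n\kappa\hh\le4.2\,\eta nG .
\end{equation}

\emph{Step 3: The leading coefficient.} Use the local coordinates $\xi=x-x(z)$ and $\xi'=x'-x(z')$. Since $H\ne H'$, we have $x(z)^2\ne x(z')^2$, so $(z,z')$ lies on none of $L,L',D_1,D_2$. Apply Lemma \ref{lemma:dyson} to $D=\dv(\Phi_{00})+V$. By \eqref{eq:V}, we have $\Sigma\le20\eta^2n^2+O(n)$. Hence, for large $n$,
\[
\nu(\Phi_{00})\le(\sqrt{20}\,\eta+10\eta^2)n+o(n)\le4.6\,\eta n .
\]
Let $\xi^j\xi'^{j'}$ be a monomial of least valuation occurring in $\Phi_{00}$. Then
\begin{equation}\label{eq:index}
jH+j'H'=G\,\nu(\Phi_{00})\le4.6\,\eta nG .
\end{equation}
Let $c_{\alpha\beta}$ be the coefficient of this monomial in $\Phi_{\alpha\beta}$, and let $\tau_i=T_i(z,z')$. By minimality, $c_{\alpha\beta}=c_{00}\tau_1^{\alpha e_1}\tau_2^{\beta e_2}$. So the vector $(c_{\alpha\beta})$ has height $e_1h(\tau_1)+e_2h(\tau_2)$. Estimating its entries by Lemma \ref{lemma:taylor} at $z$ and at $z'$, we obtain
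\begin{multline}\label{eq:upper}
e_1h(\tau_1)+e_2h(\tau_2)\le h(\Phi)+dH+d'H'\\+6(jH+j'H')+(d+d')\log2+O(\log n).
\end{multline}

\emph{Step 4: Conclusion.} By Lemma \ref{lemma:diff}, and since $h(a_0)\le\hh$,
\[
h(\tau_2)\ge2|w+w'|^2-5\hh\ge2(H+H')+4\ip{w}{w'}-13\hh .
\]
The same holds for $\tau_1$, with $u,u'$ in place of $w,w'$. So the left hand side of \eqref{eq:upper} is at least
\[
k(H+H')+2nG\gamma\sqrt{1-\eta^2}-6.5\,k\hh+O(1).
\]
On the right, $dH+d'H'=k(H+H')+2nG+O(1)$. As $\kappa\ge100$ and $\hh\ge3$, we also have
\[
6.5\,k\hh+(d+d')\log2\le n\kappa\hh\le\eta^3nG .
\]
Insert these estimates, \eqref{eq:hPhi} and \eqref{eq:index} into \eqref{eq:upper}, divide by $2nG$, and let $n\to\infty$. We find
\[
\gamma\sqrt{1-\eta^2}\le1+2.1\eta+13.8\eta+\eta^3/2\le1+16\eta,
\]
whence $\gamma\le1+17\eta$.
\end{proof}

\subsection{Points of comparable heights}\label{subsec:near}
Here we place $(z,z')$ on an irreducible curve carrying an automorphism that exchanges $w+w'$ and $w-w'$. These two points must then have almost the same height.

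\begin{proof}[Proof of Proposition \ref{prop:near}]
Replacing $z'$ by $\sigma_2(z')$ if necessary, assume that $\lambda\ge1$. By Dirichlet's theorem, there are coprime integers $a,b$ with $1\le b\le Q$ and $|b\lambda-a|\le1/Q$. Then $b\le a\le1.0001\lambda Q$. In particular, $|u'|\ge|u|\ge6a\sqrt\hh$. Choose $P_0\in E_1(\Qbar)$ with $aP_0=u'$, and put $c=u-bP_0$. We have
\begin{equation}\label{eq:c}
a|P_0|=|u'|,\qquad a|c|\le|u|/Q .
\end{equation}

\emph{Step 1: The curve.} Consider the functions $g=t_1\circ([b]+c)$ and $g'=t_1\circ[a]$ on $E_1$. Since $t_1$ has two simple zeros and one double pole, $g$ and $g'$ have $2b^2$ and $2a^2$ zeros, all simple, and only double poles. So neither is a square.

If $gg'$ were a square, then $g$ and $g'$ would have the same zeros. This forces $a=b=1$ and $\dv(g/g')=2(\infty)-2(-c)$. As $g/g'$ is a square, $(\infty)-(-c)$ is principal. Hence $u=u'$, which contradicts $x(z)^2\ne x(z')^2$.

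Thus $\Qbar(E_1)(\sqrt g,\sqrt{g'})$ has degree $4$ over $\Qbar(E_1)$. Since $\Qbar(X)=\Qbar(E_1)(\sqrt{t_1})$, the fibre product
\[
\{(\pi,Z,Z')\in E_1\times X\times X:\varphi_1(Z)=b\pi+c,\ \varphi_1(Z')=a\pi\},
\]
which is finite and flat of degree $4$ over $E_1$, is irreducible. Let $Y$ be its normalisation, and regard $\pi,Z,Z'$ as morphisms on $Y$. Applying $\sigma_1$ to $Z$ or to $Z'$ defines automorphisms of $Y$.

The morphisms $\varphi_2\circ Z$ and $\varphi_2\circ Z'$ have degrees $4b^2$ and $4a^2$. The morphisms $\psi_\pm=\varphi_2\circ Z\pm\varphi_2\circ Z'$ differ by an automorphism of $Y$. By the parallelogram law for degrees, both have degree $4(a^2+b^2)$. So the functions $S=t_1\circ\pi$ and $U=t_2\circ\psi_+$ have degrees $8$ and $8(a^2+b^2)$. Both are invariant under applying $\sigma_1$ to $Z$ and $Z'$ simultaneously. Hence the irreducible polynomial $P$ with $P(S,U)=0$ has partial degrees
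\[
q=\deg_UP\le4,\qquad p=\deg_SP=(a^2+b^2)q\le8a^2 .
\]

\emph{Step 2: The height of $P$.} Every zero of $P$ comes from a point of $Y$. At a point where $S$ is a root of unity, Lemma \ref{lemma:diff} gives $|\pi|^2\le2\hh$, and then
\[
|\varphi_2(Z)|^2+|\varphi_2(Z')|^2\le|b\pi+c|^2+|a\pi|^2+8\hh\le2|c|^2+14a^2\hh .
\]
Therefore $h(U)\le2|\psi_+|^2+4\hh\le8|c|^2+60a^2\hh$ at such a point. By Lemma \ref{lemma:hP}, the quantity $\mathcal L$ of Theorem \ref{thm:habegger} satisfies
\[
\mathcal L\le32|c|^2+240a^2\hh+(2p+3q)\log2\le32|c|^2+250a^2\hh .
\]
Together with \eqref{eq:c}, this gives
\begin{equation}\label{eq:pL}
\sqrt{p\mathcal L}\le16|u|/Q+45a^2\sqrt\hh .
\end{equation}

\emph{Step 3: Conclusion.} Put $\alpha=t_1(P_0)$ and $\beta_\pm=t_2(w\pm w')$. These values are finite, because $P_0$ has infinite order and $x(z)^2\neq x(z')^2$. The points $(P_0,z,z')$ and $(P_0,z,\sigma_1(z'))$ of the fibre product show that $P(\alpha,\beta_\pm)=0$. By Lemma \ref{lemma:diff} and \eqref{eq:c},
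\[
\tfrac pq\,h(\alpha)\le4|u'|^2+8a^2\hh\le9|u'|^2,\qquad h(\beta_\pm)\le8|u'|^2+36\hh\le9|u'|^2 .
\]
Multiplying the inequality of Theorem \ref{thm:habegger} by $p$, we get
\[
\bigl|\tfrac pq\,h(\alpha)-h(\beta_\pm)\bigr|\le15|u'|\sqrt{p\mathcal L}.
\]
On the other hand, $h(\beta_+)-h(\beta_-)$ differs from $8\ip{w}{w'}$ by at most $8\hh$, again by Lemma \ref{lemma:diff}. Using \eqref{eq:pL}, we conclude that
\[
|\ip{w}{w'}|\le\hh+\tfrac{15}4|u'|\sqrt{p\mathcal L}\le\frac{60}Q|u||u'|+170\lambda^2Q^2\sqrt\hh\,|u'| .
\]
By the hypothesis on $|u|$, the last term is at most $29|u||u'|/Q$.
\end{proof}

\section{Rational points}\label{sec:points}
\subsection{Bielliptic curves}
\begin{proof}[Proof of Theorem \ref{thm:intro} and Corollary \ref{cor:rank2}]
The substitution $(x,y)\mapsto(1/x,y/x^3)$ exchanges $E_1$ and $E_2$ and preserves $h(X)$ and $h(x)$. So we may assume that $E_1(K)$ has rank at most $1$. The theorem is then Theorem \ref{thm:main}\,\ref{main:b} with $\Gamma_i=E_i(K)$.

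In the corollary, either one quotient has rank $0$, and then $h(x)\le2\hh$ for all rational points by Lemma \ref{lemma:diff}, or both have rank $1$, and the theorem applies with $r=1$. The points below the bound are found by a finite search. An exceptional point is affine with $xy\ne0$, so its orbit has exactly four elements.
\end{proof}

\subsection{Quadratic twists}\label{subsec:twists}
The height $h(X)$ is invariant under quadratic twists. On a sufficiently large twist, every non-Weierstrass rational point is therefore exceptional.

\begin{cor}
Let $f\in\Z[x]$ be as in \eqref{eq:X}, with coefficients of absolute value at most $B$. Let $d$ be a squarefree integer with
\[
\log|d|>7\cdot10^{20}(r+1)^{14}(\log B+3).
\]
If the elliptic quotients of $X_d\colon dy^2=f(x)$ have ranks at most $1$ and at most $r$ over $\Q$, then $X_d$ has at most $4r$ rational points that are not Weierstrass points.
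\end{cor}
\begin{proof}
Write the $x$-coordinate of such a point as $(m:n)$, with $m,n$ coprime integers. The homogenisation of $f$ takes at $(m,n)$ a non-zero value divisible by $d$. So $|d|\le4Be^{6h(x)}$, and $h(x)$ exceeds the bound of Theorem \ref{thm:intro}.
\end{proof}

For $r=1$, a single non-Weierstrass point $(x,y)$ thus determines $X_d(\Q)$: it consists of $(\pm x,\pm y)$ and the rational Weierstrass points. Stoll \cite{Stoll} proved results of this kind by Chabauty's method, for twists of rank less than the genus.

\subsection{Curves that need not be bielliptic}
Let $X/\Q$ now be any curve of genus $2$. Embed it in $J$ over $\Qbar$ using a Weierstrass point, and let $|\cdot|^2$ be the canonical height attached to the symmetric divisor $\Theta=X$. Twice a Weierstrass point is a canonical divisor, so rational points of $X$ define vectors in $J(\Q)\otimes\R$. The compactness argument in the next lemma is in the spirit of \cite{Hab09}.

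\begin{lemma}\label{lemma:sep}
One can compute $B,\theta>0$ such that, for any distinct $z,z'\in X(\Q)$ of norm at least $B$, the unit vectors $z/|z|$ and $z'/|z'|$ are at distance at least $\theta$.
\end{lemma}
\begin{proof}
Assume that $\lambda_0=|z'|/|z|\ge1$, and let $I=[1.15,10^6]$. If $\lambda_0\notin I$ and $|z|$ exceeds a computable bound, then $\ip{z}{z'}\le\frac34|z||z'|$, by the explicit Mumford and Vojta inequalities of \cite[\S1.3]{YYZ}. It remains to treat $\lambda_0\in I$.

For $\lambda=a/b\in\Q$, let $N_\lambda$ be $b^{-2}$ times the class of the pullback of $\Theta$ by $(z,z')\mapsto bz'-az$. It has $|z'-\lambda z|^2$ as a height function. It is a quadratic polynomial in $\lambda$, so it is defined for real $\lambda$ too. If $\Delta$ is the diagonal, then $N_\lambda$ is numerically equivalent to $2\lambda^2F+2F'+\lambda(\Delta-F-F')$, so $N_\lambda^2=4\lambda^2$.

Let $C\subset X\times X$ be an irreducible curve with normalisation $\tilde C$, and let $\pi,\pi'\colon\Jac(\tilde C)\to J$ be induced by the projections. Then $N_\lambda\cdot C$ is the value at $\pi'-\lambda\pi$ of a positive definite quadratic form on $\Hom(\Jac(\tilde C),J)\otimes\R$. Suppose that it vanishes for some $\lambda\ne0$. Then $\pi'=\lambda\pi\neq0$ and $\lambda\in\Q$, so the two pullbacks to $\tilde C$ of every regular differential on $X$ differ by the factor $\lambda$. The two projections therefore have the same composite with the canonical map. Hence $C$ is the graph of the identity or of the hyperelliptic involution, and $\lambda=\pm1$.

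A real class on a surface is ample if it has positive square and positive degree on every curve \cite{CP}. So $N_\lambda$ is ample for all $\lambda\in I$. As the ample cone is open and $I$ is compact, there is an integer $m\geq 1$ such that the finitely many rational classes
\[
N_\lambda-4m^{-2}\,\mathrm{pr}_1^*(\Theta|_X),\qquad\lambda\in I\cap m^{-1}\Z,
\]
are ample. We find such an $m$ by searching for projective embeddings given by multiples of these classes. The embeddings yield computable lower bounds for the associated heights. So there is a computable $c$ with $|z'-\lambda z|\ge2|z|/m-c$ for all these $\lambda$ and all $z,z'$. Choosing $\lambda$ within $1/m$ of $\lambda_0$, we get $|z'-\lambda_0z|\ge|z|/m-c$. We conclude on dividing by $|z'|\le10^6|z|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\rho$ be the rank of the N\'eron--Severi group. If $\rho=1$, then $J(\Q)\otimes\R$ contains at most two unit vectors, and Lemma \ref{lemma:sep} suffices.

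Let $\rho\ge2$. The semisimple algebra $\End_\Q(J)\otimes\Q$ embeds in $M_2(\Q)$ through its action on the tangent space. So either $\rho=2$, or this algebra is $M_2(\Q)$, in which case $\rho=3$ and $J(\Q)$ has even rank. In both cases, $J(\Q)$ has rank at most $2$.

The N\'eron--Severi group provides a non-zero $\phi\in\End_\Q(J)$ of trace zero that is fixed by the Rosati involution. It is self-adjoint for the height pairing, and $\phi^2$ is a positive integer. Write $z=z^++z^-$ for the orthogonal decomposition into its two eigenspaces. Up to a constant factor, $\ip{\phi z}{z}$ is the canonical height of a symmetric line bundle whose restriction to $X$ has degree $0$. This restriction is fixed by the hyperelliptic involution, so it is torsion. Hence $|z^+|^2-|z^-|^2$ is bounded on $X(\Qbar)$ by a computable constant.

Consequently, if $z\in X(\Q)$ has norm above a computable bound, then both eigenspaces in $J(\Q)\otimes\R$ are lines. If $e^+$ and $e^-$ are unit vectors spanning them, then $z/|z|$ is within $\theta/3$ of one of the four vectors $(\pm e^+\pm e^-)/\sqrt2$. By Lemma \ref{lemma:sep}, each of these accounts for at most one point.
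\end{proof}

\subsection{Sharpness}\label{subsec:sharp}
We end by showing that Theorem \ref{thm:main}\,\ref{main:b} fails with $r-1$ exceptions, for any bound depending only on $X$ and $r$, and that with $r$ exceptions the bound must grow at least linearly in $h(X)$.

\begin{prop}
Let $X/\Qbar$ be as in \eqref{eq:X}, let $r\ge0$ and let $B>0$. There are subgroups $\Gamma_i\subset E_i(\Qbar)$, of rank $1$ for $i=1$ and at most $r$ for $i=2$, and points $z_0,\dots,z_r$ mapping into $\Gamma_1\times\Gamma_2$, with distinct values of $x^2$, such that
\[
h(z_0)\ge(h(X)-3)/6,\qquad h(z_1),\dots,h(z_r)>B .
\]
\end{prop}
\begin{proof}
The heights of the three roots of the cubic defining $E_1$ add up to at least $h(X)-3\log2$. So some Weierstrass point $z_0$ satisfies the first inequality. Its images in $E_1$ and $E_2$ are torsion. Let $P\in E_1(\Qbar)$ have infinite order, and let $z_1,\dots,z_r$ be preimages under $\varphi_1$ of distinct, sufficiently large, positive multiples of $P$. By Lemma \ref{lemma:diff}, their heights exceed $B$. Take $\Gamma_1$ to be generated by $P$ and $\varphi_1(z_0)$, and $\Gamma_2$ by $\varphi_2(z_0),\dots,\varphi_2(z_r)$.
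\end{proof}

\end{document}
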